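\documentclass{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hd}{\dim_{\textup{H}}}
\newcommand{\pd}{\dim_{\textup{P}}}
\newcommand{\ubd}{\overline{\dim}_{\textup{B}}}
\newcommand{\lbd}{\underline{\dim}_{\textup{B}}}
\newcommand{\hp}{\dim_{\textup{H}}^{\textup{pl}}}
\newcommand{\pp}{\dim_{\textup{P}}^{\textup{pl}}}
\newcommand{\ubp}{\overline{\dim}{}_{\textup{B}}^{\textup{pl}}}
\newcommand{\lbp}{\underline{\dim}{}_{\textup{B}}^{\textup{pl}}}
\newcommand{\eps}{\epsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Projection Theorems without Transversality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the dimensions of almost all images of a set under an arbitrary linear family of maps into the plane, assuming neither transversality nor curvature. The Hausdorff, packing and box dimensions of the images are almost surely constant, and are given by profiles defined by covering the set with `planks'. The Hausdorff profile also gives the dimension of every union of lines in $\R^3$, and of every union of planes of codimension two in $\R^n$. The proof compares plank covers with a capacity by means of an equilibrium measure, and extends the Kakeya estimate of Wang and Zahl from lines to planes of codimension two. Among the applications, the dimensions of planar self-affine sets are almost surely independent of the translations, whatever the norms of the contractions.
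\end{abstract}

\maketitle

\section{Introduction}

The theorems of Marstrand \cite{Mar} and Mattila \cite{Mat} say that a Borel set $E\subset\R^n$ satisfies
\[
\hd \pi_V E=\min\{\hd E,m\}
\]
for almost all $m$-dimensional subspaces $V$. Box and packing dimensions may drop under every projection, but Falconer and Howroyd \cite{FH} found that they too take a single value almost surely, called a dimension profile. Falconer \cite{Fa21} expressed these profiles by capacities, and Burrell, Falconer and Fraser \cite{BFF} developed that method into a projection theorem for intermediate dimensions. All of these results depend on transversality: each pair of points is separated, at the expected rate, by most maps in the family.

What replaces them when transversality fails? For general families there are lower bounds \cite{JJK}, and for suitably curved families the conclusion of Marstrand's theorem survives \cite{GGW}. For families which genuinely compress some sets, even the existence of an almost sure value is a problem. F\"assler and Orponen \cite{FO} proved it for projections onto subspaces containing a fixed subspace. The difficulty is already apparent for the maps
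\[
\pi_t:\R^2\times\R^2\to\R^2,\qquad \pi_t(x,v)=x+tv\qquad(t\in\R).
\]
Here $\pi_tE$ is the section at height $t$ of a union of lines in $\R^3$, so a formula for its dimension must contain the Kakeya conjecture in $\R^3$.

That conjecture was proved by Wang and Zahl \cite{WZ}. Together with work of Keleti and M\'ath\'e \cite{KM}, their theorem shows that extending segments in $\R^3$ to full lines does not increase the dimension of their union, as conjectured in \cite{Kel}. Sharp lower bounds for unions of lines and planes in terms of the dimension of the family are given in \cite{Zahl,Gan}. H\'era, Keleti and M\'ath\'e \cite{HKM} studied when the dimension of such a union is determined by its sections, and connected this question with the Kakeya problem. To our knowledge, the exact dimension of an arbitrary union has been available only in codimension one \cite{FM}.

In this paper we settle the projection problem for every linear family of maps into the plane, see Theorem \ref{main}, and we find the dimension of every union of planes of codimension two, see Theorem \ref{union}. In both cases the answer is a profile which records how efficiently the set can be covered by planks.

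The strategy comes from \cite{BFF}. There an equilibrium measure is used twice at each scale. Its potential is small on its support, so the measure is not concentrated. Its potential is also large at \emph{every} point of the set, which produces a cover costing only a logarithmic factor more than the capacity. We carry this out for planks in Section \ref{seccap}. The transversality estimate of \cite{BFF} is then replaced by a Kakeya estimate, Theorem \ref{kak}. For one-parameter families this is a reformulation of the theorem of Wang and Zahl, which we use and do not reprove. For several parameters it requires a further argument. Consequences and limitations are collected in the last section.

\section{Planks and Dimension Profiles}

Fix $k\geq1$. For $z=(z_0,\dots,z_k)\in(\R^2)^{k+1}$ and $t\in\R^k$ let
\[
\pi_tz=z_0+t_1z_1+\dots+t_kz_k\in\R^2 .
\]
Every $k$-parameter affine family of maps into the plane factors through this one. The graph of $t\mapsto\pi_tz$ is a plane of codimension two in $\R^2\times\R^k$, and for $E\subset(\R^2)^{k+1}$ we denote the union of these planes by
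\[
\Gamma(E)=\{(\pi_tz,t):z\in E,\ t\in\R^k\}.
\]

A \emph{plank} is a set
\[
P=z+R\times\dots\times R\subset(\R^2)^{k+1},
\]
where $R\subset\R^2$ is a closed rectangle centred at the origin, in any orientation. The same rectangle is used in all $k+1$ factors. If $R$ has sides $a\geq b>0$, we call these the \emph{sides} of $P$, we call $b$ its \emph{width} and $A(P)=ab$ its \emph{area}. As with the singular value function of \cite{Fa88}, put
\[
\phi^s(P)=\begin{cases}a^s&0<s\leq1\\ ab^{s-1}&1\leq s\leq2.\end{cases}
\]
Note that
\begin{equation}\label{phi}
\phi^s(P)\leq\delta^{s-2}A(P)\qquad\text{if }b\geq\delta .
\end{equation}
The \emph{Hausdorff plank profile} of $E$ is
\[
\hp E=\inf\Big\{s\in(0,2]:\ \inf\sum_i\phi^s(P_i)=0\Big\},
\]
where the inner infimum is over countable covers of $E$ by planks. We take $\hp E=2$ if there is no such $s$. Since $\phi^s(P)$ decreases in $s$ once it is below $1$, this profile is countably stable.

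Throughout, $\delta$ is of the form $2^{-n}$. For bounded non-empty $E$ let
\[
S_\delta(E)=\inf\Big\{\sum_iA(P_i):\ \{P_i\}\text{ is a cover of $E$ by planks of width at least }\delta\Big\}.
\]
The \emph{box plank profiles} are
\[
\lbp E=\liminf_{\delta\to0}\frac{\log(\delta^{-2}S_\delta(E))}{-\log\delta},\qquad
\ubp E=\limsup_{\delta\to0}\frac{\log(\delta^{-2}S_\delta(E))}{-\log\delta},
\]
and they are unchanged on taking the closure of $E$. The \emph{packing plank profile} $\pp E$ is the infimum of $\sup_i\ubp E_i$ over countable covers of $E$ by bounded sets $E_i$.

We write $|\cdot|$ for both Euclidean norm and Lebesgue measure, and $N_\delta(F)$ for the number of half-open dyadic squares of side $\delta$ that meet $F\subset\R^2$. We fix $L\geq1$ and work in the balls
\[
Z=\{z:|z|\leq L\},\qquad I=\{t:|t|\leq L\}.
\]
The letter $c$ stands for positive constants that depend only on $k$ and $L$ and may change from line to line.

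\begin{lemma}\label{upper}
Let $E$ be bounded and non-empty. Then for all $t\in\R^k$,
\begin{align*}
\hd\pi_tE&\leq\hp E, & \pd\pi_tE&\leq\pp E,\\
\lbd\pi_tE&\leq\lbp E, & \ubd\pi_tE&\leq\ubp E.
\end{align*}
Moreover, $\hd\Gamma(E)\leq k+\hp E$.
\end{lemma}

\begin{proof}
We may assume $E\subset Z$ and $t\in I$. The image of a plank $P$ under $\pi_t$ lies in a translate of $cR$. This meets at most $c\delta^{-2}A(P)$ squares of side $\delta\leq b$, and has $s$-dimensional Hausdorff content at most $c\phi^s(P)$. The first four inequalities follow.

Now suppose $\phi^s(P)<1$. If $s\geq1$, then the part of $\Gamma(P\cap Z)$ over $I$ is covered by $c(a/b)b^{-k}$ cubes of side $b$. If $s\leq1$, it is covered by $ca^{-k}$ cubes of side $a$. In both cases its $(k+s)$-dimensional content is at most $c\phi^s(P)$, giving the last inequality.
\end{proof}

It is useful to have a finite supply of planks at each scale. Call a plank \emph{standard} at scale $\delta$ if it meets $Z$, its sides are powers of $2$ in $[\delta,1]$, its centre lies in $\frac{\delta}{4}\mathbb{Z}^{2k+2}$, and the angle of its rectangle is a multiple of $\delta$ in $[0,\pi]$. For small $\delta$ there are at most $\delta^{-N}$ standard planks, where $N=2k+4$. Rounding the sides, angle and centre shows the following:
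\begin{equation}\label{std}
\begin{gathered}
\text{if $P$ has width at least $\delta$, then $P\cap Z$ is covered by}\\
\text{at most $c$ standard planks, each of area at most $A(P)$.}
\end{gathered}
\end{equation}

\section{Capacities and Covers}\label{seccap}

For non-empty $E\subset Z$, define the \emph{capacity} $C_\delta(E)$ to be the supremum of $\mu(E)$ over finitely supported measures $\mu$ on $E$ such that $\mu(P)\leq A(P)$ for all planks of width at least $\delta$. The aim of this section is the following counterpart of \cite[Proposition 4.2]{BFF}.

\begin{prop}\label{equiv}
For all sufficiently small $\delta$ and all non-empty $E\subset Z$,
\[
C_\delta(E)\leq S_\delta(E)\leq c\log(1/\delta)\,C_\delta(E).
\]
\end{prop}

A point lies in polynomially many standard planks, rather than the logarithmically many annuli of \cite{BFF}. We compensate by using an energy of high degree. Let $\mathcal P$ be the set of standard planks and let $p=\lceil\log_2\#\mathcal P\rceil+2$. The \emph{energy} of a measure $\mu$ and its \emph{potential} at $z$ are
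\[
\mathcal E(\mu)=\sum_{P\in\mathcal P}\frac{\mu(P)^p}{A(P)^{p-1}},\qquad
U^\mu(z)=\sum_{P\in\mathcal P,\,P\ni z}\Big(\frac{\mu(P)}{A(P)}\Big)^{p-1}.
\]

\begin{lemma}\label{equil}
Let $X\subset Z$ be finite and non-empty. There are a probability measure $\mu$ on $X$ and a number $m>0$ such that $U^\mu(z)\geq m^{p-1}$ for all $z\in X$, with equality on the support of $\mu$.
\end{lemma}

\begin{proof}
Let $\mu$ minimise $\mathcal E$ among probability measures on $X$, and write $\mathcal E(\mu)=m^{p-1}$. The derivative of $\mathcal E$ at $\mu$ along the segment towards the unit mass at $z$ is $p(U^\mu(z)-\mathcal E(\mu))$, and this must be non-negative. Since $\int U^\mu\,d\mu=\mathcal E(\mu)$, equality holds on the support.
\end{proof}

The Besicovitch covering theorem, which is used in \cite{BFF} to pass from the potential to a cover, is not available for planks. In its place we use the familiar random rounding of a fractional cover, compare \cite{Lov}.

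\medskip
\noindent{\bf Proof of Proposition \ref{equiv}.}
The left-hand inequality follows by summing $\mu(P_i)\leq A(P_i)$ over a cover. For the other, let $X$ be a maximal $\delta$-separated subset of $E$, so that $\#X\leq\delta^{-N}$. Take $\mu$ and $m$ from Lemma \ref{equil}, and set
\[
w_P=\Big(\frac{\mu(P)}{mA(P)}\Big)^{p-1}\qquad(P\in\mathcal P).
\]
Then $\sum_{P\ni z}w_P\geq1$ for $z\in X$, with equality on the support of $\mu$. The equality has two consequences. First, $w_P\leq1$ for all $P$, that is $\mu(P)\leq mA(P)$, so by \eqref{std}
\begin{equation}\label{caplow}
1/m\leq c\,C_\delta(E).
\end{equation}
Second, integrating it gives $\sum_Pw_P\mu(P)=1$.

Call $P$ \emph{heavy} if $\mu(P)\geq\frac12mA(P)$. The weights of the other planks total at most $2^{1-p}\#\mathcal P\leq\frac12$. Hence
\[
\sum_{P\ni z,\ P\text{ heavy}}w_P\geq\frac12\quad(z\in X),\qquad
\sum_{P\text{ heavy}}w_PA(P)\leq\frac2m .
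\]
Let $\ell=\log(4\#X)$, and select each heavy $P$ independently with probability $\min\{1,2\ell w_P\}$. A given point of $X$ is left uncovered with probability at most $e^{-\ell}=1/(4\#X)$, and the expected total area selected is at most $4\ell/m$. So some selection covers $X$ and has total area at most $8\ell/m$. Tripling the sides of its planks gives a cover of $E$. Thus $S_\delta(E)\leq72\ell/m$, and \eqref{caplow} completes the proof. \hfill$\square$

\section{Capacities and Kakeya Estimates}\label{seckak}

We next show that a measure which is not concentrated in planks has large projections. A \emph{$(\delta,m)$-measure} is a finitely supported measure $\mu$ on $Z$, of mass at most $1$, such that $\mu(P)\leq mA(P)$ for all planks of width at least $\delta$. A \emph{shading} of $\mu$ is a measurable set $G\subset\operatorname{spt}\mu\times I$. We write $G_t=\{z:(z,t)\in G\}$ and $G^z=\{t:(z,t)\in G\}$, and put
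\[
\|G\|=\int|G^z|\,d\mu(z),\qquad V_\delta(G)=\delta^2\int_IN_\delta(\pi_tG_t)\,dt .
\]

\begin{theorem}\label{kak}
Given $k$, $L$ and $\eps>0$, there is $\eta>0$ such that the following holds for all sufficiently small $\delta$. If $G$ is a shading of a $(\delta,m)$-measure and $\|G\|\geq\delta^\eta$, then
\[
V_\delta(G)\geq\delta^\eps/m .
\]
\end{theorem}

We start from the following result, in which a $\delta$-tube is the $\delta$-neighbourhood of a unit segment in $\R^3$ and $\delta$ need not be dyadic.

\begin{theorem}[Wang and Zahl {\cite[Theorem 1.2]{WZ}}]\label{wz}
For each $\eps>0$ there is $K>1$ such that the following holds for all sufficiently small $\delta$. Let $\mathbb T$ be a set of $\delta$-tubes in the unit ball such that every $a\times b\times2$ rectangular prism contains at most $100ab\delta^{-2}$ of them. For $T\in\mathbb T$ let $Y(T)\subset T$ be measurable with $|Y(T)|\geq\lambda|T|$. Then
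\[
\Big|\bigcup_{T\in\mathbb T}Y(T)\Big|\geq\delta^\eps\lambda^K(\#\mathbb T)|T| .
\]
\end{theorem}

\begin{lemma}\label{pencil}
Theorem \ref{kak} holds when $k=1$.
\end{lemma}

\begin{proof}
Replace $t$ by $t/(4L)$ and $z$ by $(z_0,4Lz_1)/(40L^2)$. This affects $m$, $\|G\|$ and the required bound only by constant factors, so we may assume that $|z|\leq\frac1{10}$ and $I=[-\frac14,\frac14]$. Let $\lambda=\|G\|$. The points $z$ with $|G^z|\geq\lambda/2$ have $\mu$-measure at least $\lambda$. Let $\mu'$ be the normalised restriction of $\mu$ to them, and let $n=\lfloor\delta^{\eps-2}\lambda/m\rfloor$. If $n=0$ then $V_\delta(G)\geq\delta^2\lambda\geq\delta^\eps\lambda^2/m$, which suffices. So assume $n\geq1$.

Sample $n$ points independently from $\mu'$, and fix $J=3+N/\eps$. The expected number of sample points in a standard plank $P$ is at most $\delta^{\eps-2}A(P)$. The probability that there are at least $j=\lceil J\delta^{-2}A(P)\rceil$ of them is therefore at most $(e\delta^\eps/J)^j\leq\delta^{\eps J}$. By a union bound and \eqref{std}, there is a sample in which every plank of width at least $\delta$ contains at most $cJ\delta^{-2}A(P)$ points. This sample has a $\delta$-separated subset $X$ with $\#X\geq n/(cJ)$.

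Let $\delta'=\delta/(c_0J)$, where $c_0$ is a large constant. For $z\in X$ let $T_z$ be the $\delta'$-tube about the unit segment of the line $\{(\pi_tz,t)\}$ centred at $(z_0,0)$. We check the hypothesis of Theorem \ref{wz}. Suppose an $a\times b\times2$ prism $W$ contains one of these tubes, and let
\[
D=\{y\in\R^2:(y,0)\in W-W\}.
\]
The convex set $W-W$ has volume $16ab$, and contains $D\times\{0\}$ and points at heights $\pm\frac12$. Hence $|D|\leq48ab$. Also, $D$ is convex and symmetric and contains a disc of radius $\delta'$. If $T_z,T_{z'}\subset W$ then $\pi_{\pm1/4}(z-z')\in D$, so $z-z'\in4D\times4D$. It follows that all $z$ with $T_z\subset W$ lie in one plank with sides $a'\geq b'\geq\delta'$ and $a'b'\leq cab$.

If $a'<\delta/4$, this plank contains only one point of $X$. Otherwise, increasing its sides to at least $\delta$ multiplies its area by at most $4\delta/\delta'$. It then contains at most $cJab/(\delta\delta')$ points of $X$, which is at most $100ab/\delta'^2$ if $c_0$ is large enough.

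Now apply Theorem \ref{wz} with $Y(T_z)=\{(y,t):t\in G^z,\ |y-\pi_tz|<\delta'\}$. These sets have density at least $c\lambda$ in their tubes, and their union has volume at most $9V_\delta(G)$. We obtain
\[
V_\delta(G)\geq c_\eps\,\delta^{2\eps}\lambda^{K+1}/m,
\]
where $c_\eps>0$ is independent of $\delta$. Since $\eps$ is arbitrary, the lemma follows.
\end{proof}

For $k\geq2$ we apply Lemma \ref{pencil} along the lines through a point $t_0$ of parameter space. If the projections are too small, then each such line sorts the points of $\mu$ into heavy planks. The obstacle is that the orientation of these planks may depend on the line. We show that in an extremal counterexample it cannot, since otherwise the projection at $t_0$ would fill out discs and there would be a worse counterexample at a larger scale. The use of extremal examples and the greedy grouping into convex sets follow \cite{WZ}, and the count in Step 3 is a planar form of the hairbrush argument \cite{Wol}.

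\medskip
\noindent{\bf Proof of Theorem \ref{kak}.}
Consider sequences of data $(\delta,m,\mu,G)$ with $\delta\to0$, where $G$ is a shading of the $(\delta,m)$-measure $\mu$. Along such a sequence, write $x\lessapprox y$ if $x\leq\delta^{-o(1)}y$. Call the sequence \emph{admissible} if $\|G\|\gtrapprox1$. Let $\sigma$ be the supremum, over all admissible sequences, of
\[
\limsup\frac{\log(mV_\delta(G))}{\log\delta}.
\]
Since $V_\delta(G)\geq\delta^2\|G\|$ and $m\geq c\|G\|$, we have $\sigma\leq2$. By definition,
\begin{equation}\label{extr}
mV_\delta(G)\gtrapprox\delta^\sigma\qquad\text{along every admissible sequence.}
\end{equation}
The theorem asserts that $\sigma\leq0$. Suppose instead that $\sigma>0$. A diagonal argument gives an admissible sequence along which $V:=V_\delta(G)$ satisfies
\begin{equation}\label{bad}
mV\lessapprox\delta^\sigma .
\end{equation}
We work sufficiently far along this sequence. Put $\tau=\sigma/20$ and $\gamma=\tau\sigma/8\leq\tau/4$, and let $\rho$ be the power of $2$ with $\delta^{1-\tau}\leq\rho<2\delta^{1-\tau}$.

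\medskip
\emph{Step 1: bounds for the projected measures.}
Let $\nu_t$ be the image of $\mu|_{G_t}$ under $\pi_t$. Let $G'$ consist of those $(z,t)\in G$ for which $\pi_tz$ lies in a dyadic $\delta$-square of $\nu_t$-measure greater than $\delta^{-\gamma}\delta^2/V$. Let $G''$ consist of those for which $\pi_tz$ lies in a dyadic $\rho$-square of $\nu_t$-measure greater than $\delta^{4\gamma}\rho^2/V$. Counting such squares, and using \eqref{bad} and $\rho^\sigma\geq\delta^{\sigma-8\gamma}$, we get
\[
mV_\delta(G')\leq c\,\delta^\gamma mV\lessapprox\delta^\gamma\delta^\sigma,\qquad
mV_\rho(G'')\leq c\,\delta^{-4\gamma}mV\lessapprox\delta^{4\gamma}\rho^\sigma .
\]
Now $\mu$ is also a $(\rho,m)$-measure. By \eqref{extr}, applied at the scales $\delta$ and $\rho$, neither $\|G'\|$ nor $\|G''\|$ can exceed $\|G\|/4$ along a subsequence.

Delete $G'$ and $G''$ from $G$, keeping the number $V$ unchanged. Then $\|G\|\gtrapprox1$ and $V_\delta(G)\leq V$, and for every $t$ and every rectangle $Q\subset\R^2$,
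\begin{align}
\nu_t(Q)&\leq c\,\delta^{-\gamma}|Q|/V&&\text{if both sides of $Q$ are at least }\delta,\label{fine}\\
\nu_t(Q)&\leq c\,\delta^{4\gamma}|Q|/V&&\text{if both sides of $Q$ are at least }\rho.\label{coarse}
\end{align}

\emph{Step 2: grouping along lines.}
By the Cauchy--Schwarz inequality,
\[
\int_I\int_{G_t}|G^z|\,d\mu(z)\,dt=\int|G^z|^2\,d\mu(z)\geq\|G\|^2 .
\]
So we may fix $t_0\in I$ such that $\nu:=\mu|_{G_{t_0}}$ satisfies $\int|G^z|\,d\nu(z)\gtrapprox1$. For $v$ in the ball $B=\{v\in\R^k:|v|\leq2L\}$ put
\[
D_vz=v_1z_1+\dots+v_kz_k,\qquad \Lambda_vz=(\pi_{t_0}z,D_vz)\in(\R^2)^2,
\]
so that $\pi_{t_0+uv}z=\pi_{t_0}z+uD_vz$. Define
\[
g(v)=\int_1^2\nu(G_{t_0+uv})\,du,\qquad
h(v)=\delta^2\int_1^2N_\delta(\pi_{t_0+uv}G_{t_0+uv})\,du,
\]
where $G_t=\emptyset$ for $t\notin I$. For each $u\in[1,2]$, the map $v\mapsto t_0+uv$ has Jacobian between $1$ and $2^k$, and the image of $B$ contains $I$. Hence $\int_Bg\gtrapprox1$ and $\int_Bh\leq V$. As $g\leq1$, there is a set $\mathcal V\subset B$ with $|\mathcal V|\gtrapprox1$ on which, uniformly, $g\gtrapprox1$ and $h\lessapprox V$.

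Fix $v\in\mathcal V$, and consider the standard planks $P$ of $(\R^2)^2$, taken with respect to a ball containing all the sets $\Lambda_vZ$. Suppose that the atoms of $\nu$ in $\Lambda_v^{-1}P$ that have not yet been removed have mass at least $\delta^\gamma A(P)/V$. Then remove them and call them a \emph{group}. Repeat until no such $P$ remains. We always use the first available $P$ in a fixed order, so that the groups depend measurably on $v$.

By \eqref{std}, the image under $\Lambda_v$ of what is left of $\nu$ is a $(\delta,c\delta^\gamma/V)$-measure. If the remaining atoms contributed at least half of $g(v)$, then Lemma \ref{pencil} would give $h(v)\gtrapprox\delta^{-\gamma}V$, which is false. So the groups have total mass at least $g(v)/2$.

There are at most $c\log^2(1/\delta)$ possibilities for the sides of a standard plank. After shrinking $\mathcal V$, still with $|\mathcal V|\gtrapprox1$, we may therefore fix sides $\alpha\geq\beta\geq\delta$ with the following property. For each $v\in\mathcal V$, the union $Z_v$ of the groups whose planks have these sides satisfies $\nu(Z_v)\gtrapprox1$. We call these the \emph{$v$-groups}. They are disjoint, and each $v$-group $W$ has an $\alpha\times\beta$ rectangle $R_W$, centred at the origin, such that
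\begin{equation}\label{group}
\nu(W)\geq\delta^\gamma\alpha\beta/V,\qquad
\pi_{t_0}W\text{ and }D_vW\text{ lie in translates of }R_W .
\end{equation}
Comparing with \eqref{coarse} shows that $\beta<\rho$. For $z\in W$, let $e_v(z)$ be the direction of the side of $R_W$ of length $\alpha$, with either choice if $\alpha=\beta$.

\medskip
\emph{Step 3: the directions agree.}
We claim that for all $v,v'\in\mathcal V$,
\begin{equation}\label{angle}
\nu\{z\in Z_v\cap Z_{v'}:\angle(e_v(z),e_{v'}(z))\geq\rho/\alpha\}\leq c\,\delta^\gamma\log(1/\delta).
\end{equation}
Fix a $v$-group $W$ and $\theta\in[\rho/\alpha,\pi/2]$. Let $W_\theta$ be the set of $z\in W\cap Z_{v'}$ for which the angle lies in $[\theta,2\theta)$, and let $n$ be the number of $v'$-groups that meet $W_\theta$. Since $\beta<\rho\leq\theta\alpha$, the images of these $n$ groups under $\pi_{t_0}$ all lie in a single $c\alpha\times c\theta\alpha$ rectangle. By \eqref{group} and \eqref{coarse},
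\[
n\,\delta^\gamma\alpha\beta\leq c\,\delta^{4\gamma}\theta\alpha^2 .
\]
The intersection of $W$ with any one of these groups is mapped by $\pi_{t_0}$ into a $c\beta/\theta\times\beta$ rectangle. So by \eqref{fine} and \eqref{group},
\[
\nu(W_\theta)\leq c\,n\,\delta^{-\gamma}\frac{\beta^2}{\theta V}
\leq c\,\delta^{2\gamma}\frac{\alpha\beta}{V}\leq c\,\delta^\gamma\nu(W).
\]
Summing over $W$ and over $\theta=2^j\rho/\alpha$ gives \eqref{angle}.

\medskip
\emph{Step 4: a heavy plank.}
By the Cauchy--Schwarz inequality,
\[
\int_{\mathcal V}\int_{\mathcal V}\nu(Z_v\cap Z_{v'})\,dv\,dv'\geq\Big(\int_{\mathcal V}\nu(Z_v)\,dv\Big)^2\gtrapprox1 .
\]
In view of \eqref{angle}, there are $v'\in\mathcal V$ and $z\in Z_{v'}$ for which
\[
\mathcal V'=\{v\in\mathcal V:z\in Z_v,\ \angle(e_v(z),e_{v'}(z))<\rho/\alpha\}
\]
satisfies $|\mathcal V'|\gtrapprox1$. Let $R$ be the rectangle centred at the origin with one side of length $8\max\{\alpha,\rho\}$ in the direction $e_{v'}(z)$ and the other of length $8\rho$. Then $|R|\leq c\,\delta^{-2\tau}\alpha\beta$. Moreover, $2R_W\subset R$ whenever $v\in\mathcal V'$ and $W$ is the $v$-group containing $z$. Put
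\[
Y=\{z'\in G_{t_0}:\pi_{t_0}(z'-z)\in R\}.
\]
By \eqref{coarse}, $\nu(Y)\leq c|R|/V$. By \eqref{group}, each such $W$ is contained in $Y$ and satisfies $D_v(W-z)\subset R$. Hence, by Fubini's theorem,
\begin{equation}\label{fub}
\int_Y|\{v\in B:D_v(z'-z)\in R\}|\,d\nu(z')\gtrapprox\delta^\gamma\alpha\beta/V\gtrapprox\delta^{3\tau}|R|/V .
\end{equation}

Let $M=\delta^{-4\tau}$, and suppose that $z'_j-z_j\notin MR$ for some $j\geq1$. When the other coordinates of $v$ are fixed, the condition $D_v(z'-z)\in R$ confines $v_j$ to an interval of length at most $2/M$. Such $z'$ therefore contribute at most $c\,\delta^{4\tau}|R|/V$ to \eqref{fub}, which is negligible. So the remaining points $z'\in Y$ have mass $\gtrapprox\delta^{3\tau}|R|/V$.

These points satisfy $z'_j-z_j\in MR$ for all $j\geq1$. They also satisfy $z'_0-z_0\in cMR$, because $\pi_{t_0}(z'-z)\in R$. Thus they lie in a plank of area $cM^2|R|$, and so
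\[
\delta^{3\tau}|R|/V\lessapprox mM^2|R|,\qquad\text{that is,}\qquad mV\gtrapprox\delta^{11\tau}.
\]
Since $11\tau<\sigma$, this contradicts \eqref{bad}. \hfill$\square$

\medskip
Combining the last two sections gives the statement that we need. A \emph{$\delta$-family} $(U_t)_{t\in I}$ assigns to each $t$, in a measurable way, a union $U_t$ of dyadic squares of side $\delta$.

\begin{cor}\label{inverse}
For each $\eps>0$ there is $\eta>0$ such that the following holds for all sufficiently small $\delta$. If $E\subset Z$ and a $\delta$-family $(U_t)$ satisfy
\[
|\{t\in I:\pi_tz\in U_t\}|\geq\delta^\eta\qquad\text{for all }z\in E,
\]
then
\[
S_\delta(E)\leq\delta^{-\eps}\int_I|U_t|\,dt .
\]
\end{cor}

\begin{proof}
We may assume $E\neq\emptyset$. By the definition of capacity, $E$ carries a probability measure which is a $(\delta,m)$-measure with $m=2/C_\delta(E)$. The shading $G=\{(z,t):\pi_tz\in U_t\}$ has $\|G\|\geq\delta^\eta$ and $V_\delta(G)\leq\int_I|U_t|\,dt$. Now apply Theorem \ref{kak}, with $\eps/2$ in place of $\eps$, and Proposition \ref{equiv}.
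\end{proof}

\section{Dimensions of Projections and Unions}

Our main theorems say that the bounds in Lemma \ref{upper} are attained. Thus lying in planks is the only reason that a set can have small typical projections, or that a union of planes of codimension two can be small.

\begin{theorem}\label{main}
Let $E\subset(\R^2)^{k+1}$ be bounded and non-empty. Then for Lebesgue almost all $t\in\R^k$,
\[
\lbd\pi_tE=\lbp E\quad\text{and}\quad\ubd\pi_tE=\ubp E .
\]
If $E$ is also analytic, then for almost all $t$,
\[
\hd\pi_tE=\hp E\quad\text{and}\quad\pd\pi_tE=\pp E .
\]
In each case the left-hand side is at most the right-hand side for all $t$.
\end{theorem}

\begin{theorem}\label{union}
Let $E\subset(\R^2)^{k+1}$ be any non-empty set. Then
\[
\hd\Gamma(E)=k+\hp E .
\]
Moreover, $\hd F\geq k+\hp E$ for every $F\subset\R^2\times\R^k$ such that $\{t:(\pi_tz,t)\in F\}$ has positive outer Lebesgue measure for each $z\in E$.
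\end{theorem}

One lemma serves for both of the statements about Hausdorff dimension.

\begin{lemma}\label{haus}
Let $E\subset Z$ and $0<s<2$. For each $n$ let $(U^n_t)$ be a $2^{-n}$-family with $\int_I|U^n_t|\,dt\leq c\,2^{-n(2-s)}$. Suppose that for each $z\in E$ the set
\[
\{t\in I:\pi_tz\in U_t^n\text{ for infinitely many }n\}
\]
has positive measure. Then $\hp E\leq s$.
\end{lemma}

\begin{proof}
Let $E_n$ be the set of $z\in E$ with $|\{t\in I:\pi_tz\in U^n_t\}|\geq n^{-2}$. By the Borel--Cantelli lemma, each $z\in E$ belongs to infinitely many $E_n$. Choose $\eps>0$ with $s+2\eps\leq2$. For large $n$, Corollary \ref{inverse} gives a cover of $E_n$ by planks of width at least $2^{-n}$ and total area at most $c\,2^{n\eps-n(2-s)}$. By \eqref{phi}, the sum of $\phi^{s+2\eps}$ over this cover is at most $c\,2^{-n\eps}$. For every $n_0$, the covers with $n\geq n_0$ together cover $E$. Hence $\hp E\leq s+2\eps$.
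\end{proof}

\noindent{\bf Proof of Theorem \ref{union}.}
By Lemma \ref{upper} and countable stability, only the second assertion needs proof. Again by countable stability, we may assume that $E\subset Z$ and that each of the given sets of parameters meets $I$ in positive outer measure. Clearly $\hd F\geq k$.

Suppose $\hd F<k+s$ with $0<s<2$. There is a collection of dyadic cubes, with side lengths $\ell_i$ satisfying $\sum\ell_i^{k+s}\leq1$, such that each point of $F$ lies in cubes of infinitely many sizes. Let $U^n_t$ be the section at $t$ of the union of those cubes that have side $2^{-n}$. Then $\int_I|U_t^n|\,dt\leq2^{-n(2-s)}$, and Lemma \ref{haus} gives $\hp E\leq s$. \hfill$\square$

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
The upper bounds are in Lemma \ref{upper}. For the lower bounds it is enough to consider $E\subset Z$ and $t\in I$.

\emph{Box dimensions.} We may assume that $E$ is compact. Fix $\eps>0$, take $\eta$ from Corollary \ref{inverse}, and let
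\[
T_\delta=\{t\in I:\delta^2N_\delta(\pi_tE)\leq\delta^{2\eps}S_\delta(E)\}.
\]
For $t\in T_\delta$ let $U_t$ be the union of the dyadic $\delta$-squares that meet $\pi_tE$, and let $U_t=\emptyset$ for other $t$. If $|T_\delta|\geq\delta^\eta$, then Corollary \ref{inverse} gives $S_\delta(E)\leq|I|\delta^\eps S_\delta(E)$, which is false for small $\delta$. So the measures $|T_\delta|$ are summable over $\delta=2^{-n}$, and almost every $t\in I$ satisfies
\[
N_\delta(\pi_tE)>\delta^{2\eps-2}S_\delta(E)
\]
for all small $\delta$. Taking lower and upper limits, and then letting $\eps\to0$, gives both equalities.

\emph{Packing dimension.} Write $E=f(Y_0)$, where $Y_0$ is Polish and $f$ is continuous, and fix a countable base for $Y_0$. Let $0\leq s<\pp E$. Remove from $Y_0$ every basic open set $O$ with $\pp f(O)\leq s$. Since $\pp$ is countably stable, the remaining closed set $Y$ is non-empty, and
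\[
\ubp f(O\cap Y)\geq\pp f(O\cap Y)>s
\]
for each basic $O$ that meets $Y$. For almost all $t$ we therefore have $\ubd\pi_tf(O\cap Y)>s$ for all such $O$. If $\pi_tE$ is covered by countably many closed sets, then by Baire's theorem in $Y$ one of them contains some $\pi_tf(O\cap Y)$. Hence $\pd\pi_tE\geq s$.

\emph{Hausdorff dimension.} First let $E$ be compact, and let $0<s<\hp E$. The set $T=\{t\in I:\mathcal H^s(\pi_tE)=0\}$ is Borel, since the Hausdorff content of $\pi_tE$ is upper semicontinuous in $t$. For $t\in T$ and $j\geq1$, there are finitely many dyadic squares which cover a neighbourhood of $\pi_tE$ and whose sides satisfy $\sum\ell_i^s\leq2^{-j}$. The same squares serve for all nearby parameters, so they may be chosen measurably in $t$.

For $t\in T$ let $U^n_t$ be the union of the squares of side $2^{-n}$ that are used for some $j$, and let $U^n_t=\emptyset$ for other $t$. Then $|U^n_t|\leq2^{-n(2-s)}$, and $\pi_tz\in U^n_t$ for infinitely many $n$ whenever $z\in E$ and $t\in T$. Lemma \ref{haus} now forces $|T|=0$. So $\hd\pi_tE\geq s$ for almost all $t$.

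For analytic $E$, it remains to show that $\hp E$ is the supremum of $\hp K$ over compact $K\subset E$. Let $0<u<\hd\Gamma(E)$. The analytic set $\Gamma(E)$ carries a Frostman probability measure of exponent $u$, see \cite[Appendix B]{BP}. By the Jankov--von Neumann theorem \cite[Theorem 18.1]{Kec}, this measure is the image of a measure on $E\times\R^k$ under the map $(z,t)\mapsto(\pi_tz,t)$. By inner regularity, $K\times\R^k$ has positive measure for some compact $K\subset E$. Then $\hd\Gamma(K)\geq u$, and Theorem \ref{union} gives the required conclusion. \hfill$\square$

\section{Observations and applications}

In this section $\dim$ denotes any one of $\hd$, $\pd$, $\lbd$ and $\ubd$. We first restate Theorem \ref{main} without coordinates.

\begin{cor}\label{linear}
Let $X$ be a compact metric space, let $F\subset X$ be analytic and non-empty, and let $\mathcal F$ be a finite-dimensional vector space of continuous maps $X\to\R^2$. Then for almost all $f\in\mathcal F$,
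\[
\dim f(F)=\max_{g\in\mathcal F}\dim g(F).
\]
If $f_1,\dots,f_k$ is a basis of $\mathcal F$, this value is the corresponding plank profile of
\[
E=\{(0,f_1(x),\dots,f_k(x)):x\in F\}.
\]
\end{cor}

\begin{proof}
We have $\pi_tE=(t_1f_1+\dots+t_kf_k)(F)$, so Theorem \ref{main} applies.
\end{proof}

In particular, a Marstrand-type theorem holds for every subspace of the linear maps $\R^n\to\R^2$. For two-dimensional targets this includes the constancy results of \cite{FO}. Similarly, if $F_1,F_2\subset\R^2$ are bounded analytic sets, then $\dim(F_1+tF_2)$ equals the plank profile of $F_1\times F_2$ for almost all $t\in\R$. This value is not determined by the dimensions of the two sets. For a pair of segments it is $1$ if they are parallel and $2$ otherwise.

Next, let $T_1,\dots,T_q$ be linear contractions of $\R^2$. For $a=(a_1,\dots,a_q)\in\R^{2q}$, the attractor of the maps $x\mapsto T_ix+a_i$ is the image of $\Sigma=\{1,\dots,q\}^{\mathbb N}$ under
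\[
\Pi^a(\mathbf i)=a_{i_1}+T_{i_1}a_{i_2}+T_{i_1}T_{i_2}a_{i_3}+\cdots .
\]
When all $\|T_i\|<\frac12$, the almost sure dimension of the attractor was found by Falconer \cite{Fa88} and Solomyak \cite{Sol}. Under the same condition, Feng, Lo and Ma \cite{FLM} proved almost sure constancy for the images of arbitrary analytic subsets of $\Sigma$. For larger norms transversality is lost, and Falconer's formula can fail for every $a$, see \cite{Edg}. The formula is then known under further hypotheses, such as the irreducibility and separation conditions of \cite{HR}. Constancy, however, needs no hypotheses.

\begin{cor}\label{affine}
Let $T_1,\dots,T_q$ be arbitrary linear contractions of $\R^2$, and let $F\subset\Sigma$ be analytic and non-empty. Then for almost all $a\in\R^{2q}$,
\[
\dim\Pi^a(F)=\max_{b\in\R^{2q}}\dim\Pi^b(F).
\]
This value is the plank profile of $\{(0,\Pi^{e_1}(\mathbf i),\dots,\Pi^{e_{2q}}(\mathbf i)):\mathbf i\in F\}$, where $e_1,\dots,e_{2q}$ is the standard basis of $\R^{2q}$.
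\end{cor}

\begin{proof}
The map $a\mapsto\Pi^a$ is linear, so this is Theorem \ref{main} with $k=2q$ and $t=a$.
\end{proof}

Thus, if Falconer's formula holds for a single choice of translations, then it holds for almost every choice.

The two main theorems together give the Fubini property considered in \cite{HKM} for all analytic families of planes of codimension two, and in particular for lines in $\R^3$.

\begin{cor}
If $E\subset(\R^2)^{k+1}$ is analytic and non-empty, then for almost all $t\in\R^k$,
\[
\hd\Gamma(E)=k+\hd\{y:(y,t)\in\Gamma(E)\}.
\]
\end{cor}

\begin{proof}
The section is $\pi_tE$. Apply Theorems \ref{main} and \ref{union}, using countable stability if $E$ is unbounded.
\end{proof}

We also obtain the extension property in codimension two. It was known for hyperplanes \cite{FM} and for segments in $\R^3$ \cite{KM,WZ}.

\begin{cor}
Let $\mathcal L$ be any family of $(n-2)$-planes in $\R^n$, where $n\geq3$. Suppose that $F\subset\R^n$ meets each of them in a set of positive $(n-2)$-dimensional outer measure. Then $\hd F\geq\hd\bigcup\mathcal L$.
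\end{cor}

\begin{proof}
Each plane is a graph over one of the finitely many coordinate $(n-2)$-planes. Divide $\mathcal L$ accordingly and apply Theorem \ref{union} to each part.
\end{proof}

Finally, the restriction to planar targets cannot simply be dropped. Define planks in $(\R^3)^4$ using boxes $R\subset\R^3$, and let
\[
E=\{(0,w\times e_1,w\times e_2,w\times e_3):w\in\R^3,\ |w|\leq1\}.
\]
For $t\neq0$, the set $\pi_tE=\{w\times t:|w|\leq1\}$ is a disc. On the other hand, suppose $R$ has sides $r_1\geq r_2\geq r_3$ in the directions $u_1,u_2,u_3$. The difference $w$ of two parameters belonging to the same plank satisfies $|w\times u_i|\leq cr_i$. So these parameters occupy a volume of at most $cr_2r_3^2\leq c|R|$. In any cover of $E$ the boxes therefore have total volume bounded away from zero, and the analogous profile is $3$ rather than $2$.

We have not determined the correct profile for targets of dimension $d\geq3$. Doing so would include the Kakeya problem in $\R^{d+1}$, whose solution for $d=3$ has recently been announced \cite{OAI}.

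\begin{thebibliography}{99}

\bibitem{BP} C. J. Bishop and Y. Peres, \emph{Fractals in Probability and Analysis}, Cambridge University Press, 2017.

\bibitem{BFF} S. A. Burrell, K. J. Falconer and J. M. Fraser, Projection theorems for intermediate dimensions, \emph{J. Fractal Geom.} 8 (2021), 95--116.

\bibitem{Edg} G. A. Edgar, Fractal dimension of self-affine sets: some examples, \emph{Rend. Circ. Mat. Palermo (2) Suppl.} 28 (1992), 341--358.

\bibitem{Fa88} K. J. Falconer, The Hausdorff dimension of self-affine fractals, \emph{Math. Proc. Cambridge Philos. Soc.} 103 (1988), 339--350.

\bibitem{Fa21} K. J. Falconer, A capacity approach to box and packing dimensions of projections of sets and exceptional directions, \emph{J. Fractal Geom.} 8 (2021), 1--26.

\bibitem{FH} K. J. Falconer and J. D. Howroyd, Packing dimensions of projections and dimension profiles, \emph{Math. Proc. Cambridge Philos. Soc.} 121 (1997), 269--286.

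\bibitem{FM} K. J. Falconer and P. Mattila, Strong Marstrand theorems and dimensions of sets formed by subsets of hyperplanes, \emph{J. Fractal Geom.} 3 (2016), 319--329.

\bibitem{FO} K. F\"assler and T. Orponen, Constancy results for special families of projections, \emph{Math. Proc. Cambridge Philos. Soc.} 154 (2013), 549--568.

\bibitem{FLM} D.-J. Feng, C.-H. Lo and C.-Y. Ma, Dimensions of projected sets and measures on typical self-affine sets, \emph{Adv. Math.} 431 (2023).

\bibitem{Gan} S. Gan, Hausdorff dimension of unions of $k$-planes, preprint, 2023.

\bibitem{GGW} S. Gan, S. Guo and H. Wang, A restricted projection problem for fractal sets in $\R^n$, \emph{Camb. J. Math.} 12 (2024).

\bibitem{HKM} K. H\'era, T. Keleti and A. M\'ath\'e, A Fubini-type theorem for Hausdorff dimension, \emph{J. Anal. Math.} 152 (2024).

\bibitem{HR} M. Hochman and A. Rapaport, Hausdorff dimension of planar self-affine sets and measures with overlaps, \emph{J. Eur. Math. Soc.} 24 (2022), 2361--2441.

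\bibitem{JJK} E. J\"arvenp\"a\"a, M. J\"arvenp\"a\"a and T. Keleti, Hausdorff dimension and non-degenerate families of projections, \emph{J. Geom. Anal.} 24 (2014), 2020--2034.

\bibitem{Kec} A. S. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.

\bibitem{Kel} T. Keleti, Are lines much bigger than line segments?, \emph{Proc. Amer. Math. Soc.} 144 (2016), 1535--1541.

\bibitem{KM} T. Keleti and A. M\'ath\'e, Equivalent forms of the Kakeya conjecture and duality between Hausdorff and packing dimensions for additive complements, preprint, 2022.

\bibitem{Lov} L. Lov\'asz, On the ratio of optimal integral and fractional covers, \emph{Discrete Math.} 13 (1975), 383--390.

\bibitem{Mar} J. M. Marstrand, Some fundamental geometrical properties of plane sets of fractional dimensions, \emph{Proc. London Math. Soc. (3)} 4 (1954), 257--302.

\bibitem{Mat} P. Mattila, Hausdorff dimension, orthogonal projections and intersections with planes, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 1 (1975), 227--244.

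\bibitem{OAI} OpenAI, Every four-dimensional Kakeya set has full Hausdorff dimension, preprint, 2026, github.com/openai/math.

\bibitem{Sol} B. Solomyak, Measure and dimension for some fractal families, \emph{Math. Proc. Cambridge Philos. Soc.} 124 (1998), 531--546.

\bibitem{WZ} H. Wang and J. Zahl, Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions, arXiv:2502.17655.

\bibitem{Wol} T. Wolff, An improved bound for Kakeya type maximal functions, \emph{Rev. Mat. Iberoamericana} 11 (1995), 651--674.

\bibitem{Zahl} J. Zahl, Unions of lines in $\R^n$, \emph{Mathematika} 69 (2023).

\end{thebibliography}
\end{document}
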